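# Single eigenvalue fluctuations of random matrices without independence

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider real symmetric and complex Hermitian random matrices with density proportional to $\exp(-\beta NV(H)/2)$, where $V$ is a function of the whole matrix. We assume only that the Hessian of $V$ is bounded and that a Poincaré inequality holds. We prove that each bulk eigenvalue has Gaussian fluctuations with the GOE/GUE variance, and that the eigenvalues are jointly log-correlated. We also prove the mesoscopic central limit theorem and, under a logarithmic Sobolev inequality, eigenvalue rigidity with the sharp constant.

No independence, invariance, decay of correlations or self-consistent equation is used. We realize $H$ as the endpoint of a martingale given by stochastic localization, and obtain the universal variance as a quadratic variation.

## 1. Introduction

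Wigner proposed that the fine structure of the spectrum of a large random matrix depends only on its symmetry class. This has been confirmed mainly for two families of models. In the first, the entries are independent or have decaying correlations. In the second, the law is invariant under conjugation. Nothing in Wigner's proposal singles out these families. In this paper we leave both of them and study the position of a single eigenvalue.

Let $\lambda_1\le\dots\le\lambda_N$ be the eigenvalues of the GOE ($\beta=1$) or GUE ($\beta=2$). Let $\rho$ be the density of states and $\gamma_i$ its quantiles. Gustavsson [16] and O'Rourke [22] proved that in the bulk
$$\frac{N\rho(\gamma_i)(\lambda_i-\gamma_i)}{\sqrt{\log N}}\ \Longrightarrow\ \mathcal N\Big(0,\frac1{\beta\pi^2}\Big).\tag{1.1}$$
This was extended to Wigner matrices in [25] under moment matching, and in [6, 21] in general.

Landon, Lopatto and Sosoe [20] proved (1.1) for matrices of general Wigner-type under a one-cut assumption. Their motivation was to locate the boundary between universal and model-dependent behavior. The statistic (1.1) lies close to this boundary, since the model-dependent contributions are smaller only by a factor $\sqrt{\log N}$. Their proof analyzes the quadratic vector equation of the model and expresses the variance through its stability operator. Only at the end does the leading coefficient turn out not to depend on the model.

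Our main result is that none of this structure is needed. The limit (1.1) holds whenever the logarithm of the joint density has a bounded Hessian and the Poincaré constant is $o(\log N)$, both relative to the GOE/GUE. The threshold $o(\log N)$ is sharp. This class contains all uniformly log-concave ensembles with bounded Hessian. Among them are Gaussian matrices with arbitrary long-range correlations and convex multi-matrix models far from the perturbative regime. For a general member of the class there is no equation for the density of states.

Our hypotheses require a density. The results therefore do not contain the case of discrete entries treated in [20], and they concern only the bulk.

### 1.1 Proof strategy

We observe $H$ through Gaussian noise of variance $t$, and let $t$ decrease to $0$. The conditional mean $A_t$ is a matrix martingale that ends at $H$. The Hessian bound forces its covariance to agree with that of matrix Brownian motion, up to a relative error $O(t)$. Thus $A_t$ resembles Dyson Brownian motion more and more closely as it approaches $H$. This replaces the usual steps of adding a Gaussian component and then removing it.

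These errors are far too large to locate the eigenvalues. We therefore work with the Doob martingale of the smoothed counting function, which has no drift. We need only its quadratic variation, and only to relative accuracy $o(1)$.

The integrand of this martingale is close to the conditional expectation of the imaginary part of the resolvent of $H$. We show that this is close to the imaginary part of the resolvent of $A_t$, at distance $\pi\rho t$ from the real axis. By the Ward identity, its squared Hilbert–Schmidt norm is proportional to $\pi\rho/(\pi\rho t)$. The density cancels, leaving the rate $dt/(\beta\pi^2t)$. Times between $1/N$ and a small constant produce the universal variance. Larger times are controlled by the Poincaré inequality.

Since there is no self-consistent equation, the regularity of $\rho$ must also be proved. We deduce it from a stability estimate for free convolution that is uniform in the scale.

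### 1.2 Relation to prior work

The closest work is [20]. It uses Dyson Brownian motion to split a linear statistic into a universal Gaussian and a statistic on a larger scale. Our decomposition is modeled on that idea.

For invariant ensembles, (1.1) is proved in [7]. Rigidity with the sharp constant is due to [9] for unitary ensembles, and to [5] for Wigner matrices and $\beta$-ensembles. Mesoscopic central limit theorems are known for Wigner-type matrices [20, 23], block correlated matrices [19], and matrices with summable cumulants and a bounded number of $N^{1/2-\mu}$ dependent neighbors per entry [14]. Local universality for perturbative multi-matrix models is proved in [15]. Convex potentials with bounded Hessian have been studied at the macroscopic scale in free probability [18]. To our knowledge, neither (1.1) nor sharp rigidity was known for a general class of non-invariant matrices with dependent entries.

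Stochastic localization is due to Eldan [12], and we use the formulation of [11]. It was applied to the classical central limit theorem in [13]. The method of characteristics is developed in [17, 24]. In particular, von Soosten and Warzel [24] embed the independent entries of a Wigner matrix into martingales and follow random characteristics. Lemma 5.1 adapts their argument. The lower bound for rigidity adapts Chatterjee's proof of the Sudakov–Fernique inequality [8] to martingales.

### 1.3 Organization of remainder of paper

Section 2 states the results, and Section 3 states the two propositions behind them. Section 4 constructs the martingale $A_t$, and Section 5 proves a local law for it. Sections 6 and 7 prove the two propositions. Sections 8 and 9 prove the theorems. Appendix A contains two auxiliary arguments.

## 2. Model and main results

Let $\mathcal M$ be the space of real symmetric ($\beta=1$) or complex Hermitian ($\beta=2$) $N\times N$ matrices, with inner product $\operatorname{Tr}AB$ and norm $\|\cdot\|_2$. Set $\sigma^2=2/(\beta N)$. We consider a random $H\in\mathcal M$ with density proportional to
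$$\exp\big(-V(H)/\sigma^2\big),$$
where $V:\mathcal M\to\mathbb R$ may depend on $N$. The choice $V(H)=\|H\|_2^2/2$ gives the GOE or GUE. We make two assumptions.

**(A)** The gradient $\nabla V$ is $K$-Lipschitz for $\|\cdot\|_2$, where $K\ge1$ is a constant.

**(B)** For some $1\le P\le\log N$ and all Lipschitz $F$,
$$\operatorname{Var}F(H)\le P\sigma^2\,\mathbb E\|\nabla F(H)\|_2^2 .$$

For one result we use the following stronger form of (B).

**(B′)** For some $1\le P\le\log N$ and all Lipschitz $F$,
$$\operatorname{Ent}\big(F(H)^2\big)\le2P\sigma^2\,\mathbb E\|\nabla F(H)\|_2^2 .$$

Let $n(E)=|\{j:\lambda_j\le E\}|$. For $1\le i<N$, define the classical location $\gamma_i$ by $\mathbb E\,n(\gamma_i)=i$. Define the density of states and the bulk by
$$\mathfrak m(E)=\mathbb E\,\frac1N\operatorname{Tr}\,(H-E-\mathrm iN^{-1/4})^{-1},\qquad \rho(E)=\frac1\pi\operatorname{Im}\mathfrak m(E),\qquad I_\kappa=\{E:\rho(E)\ge\kappa\}.$$
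If $\mathbb E\operatorname{Tr}H^2\le KN$, then all but $O(\kappa^{2/3}N)$ of the $\gamma_i$ lie in $I_\kappa$; see Appendix A. Throughout, $\kappa>0$ is fixed, while energies and indices may depend on $N$.

**Theorem 2.1.** *Assume (A) and (B), and let $\gamma_i\in I_\kappa$. On an extension of the probability space there is a standard Gaussian $Z$ such that*
$$\Big\|N\rho(\gamma_i)(\lambda_i-\gamma_i)-\Big(\frac{\log N}{\beta\pi^2}\Big)^{1/2}Z\Big\|_{L^2}\le C\big(\sqrt P+(\log\log N)^3\big),$$
*where $C$ depends only on $K$ and $\kappa$. The same approximation holds for $n(E)-\mathbb E\,n(E)$, for any $E\in I_\kappa$. In particular, if $P=o(\log N)$, then (1.1) holds with convergence of the second moment.*

**Remark.** The condition $P=o(\log N)$ is sharp. Add $N^{-1}\sqrt{\log N}\,\xi$ times the identity to a GOE matrix, where $\xi$ is an independent standard Gaussian. Then (A) holds and $P=1+\frac12\log N$, but the variance in (1.1) increases by $\rho(\gamma_i)^2$.

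Nor can (A) simply be dropped. A direct sum of two independent GOE matrices satisfies (B), and its counting function has twice the universal variance.

**Theorem 2.2.** *Assume (A) and (B) with $P=o(\log N)$. Fix $k$, let $\gamma_{i_1},\dots,\gamma_{i_k}\in I_\kappa$, and suppose that*
$$-\frac{\log\big(\min\{|\gamma_{i_a}-\gamma_{i_b}|,1\}+N^{-1}\big)}{\log N}\to c_{ab}.$$
*Then the variables $(\beta\pi^2/\log N)^{1/2}N\rho(\gamma_{i_a})(\lambda_{i_a}-\gamma_{i_a})$ converge jointly to a centered Gaussian vector with covariance $(c_{ab})$.*

**Theorem 2.3.** *Assume (A) and (B′) with $P=o(\log N)$. Let $I\subset I_\kappa$ be an interval with $K^{-1}\le|I|\le K$. Then, in probability,*
$$\max_{i:\,\gamma_i\in I}\frac{N\rho(\gamma_i)|\lambda_i-\gamma_i|}{\log N}\to\frac1\pi\sqrt{\frac2\beta}.$$

By (5.5) below, $I_{\kappa/2}$ contains a neighborhood of fixed size of every point of $I_\kappa$. Theorem 2.3 therefore applies around every bulk point.

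### 2.1 Results on linear spectral statistics

**Theorem 2.4.** *Assume (A) and (B). Let $E\in I_\kappa$, $0<\alpha<1$ and $f\in C_c^\infty(\mathbb R)$. Then $\operatorname{Tr}f(N^\alpha(H-E))$, centered by its mean, converges to a Gaussian with variance*
$$\frac1{2\beta\pi^2}\iint\frac{(f(x)-f(y))^2}{(x-y)^2}\,dx\,dy .$$

### 2.2 Examples

The assumptions are unchanged if any deterministic matrix is added to $H$. If $K^{-1}\le\nabla^2V\le K$, then (A) holds, and (B′) holds with $P=K$ by the Bakry–Émery criterion [3].

1. **Correlated Gaussian matrices.** The mean is arbitrary. The covariance is any operator on $\mathcal M$ between $\sigma^2/K$ and $K\sigma^2$.

2. **Log-concave ensembles.** The recently proved Kannan–Lovász–Simonovits conjecture [4] states that the Poincaré constant of a log-concave measure is at most a universal multiple of the norm of its covariance. Hence Theorems 2.1, 2.2 and 2.4 hold for every convex $V$ satisfying (A) with $\operatorname{Cov}(H)\le K\sigma^2$.

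3. **Wigner-type matrices with smooth entries.** Let the real coordinates of $\sqrt N(H-\mathbb EH)$ be independent, with densities $e^{-v_{ij}}$. Suppose that the $v_{ij}''$ and the Poincaré constants are uniformly bounded. Then (A) and (B) hold. Neither the one-cut assumption nor the boundedness assumption of [20] is needed.

4. **Multi-matrix models.** Let $(H_1,\dots,H_k)$ have density proportional to $e^{-U/\sigma^2}$, with $K^{-1}\le\nabla^2U\le K$. These bounds pass to marginals, by Prékopa's theorem and by differentiation under the integral. So all our results apply to $H_1$. Appendix A treats uniformly convex polynomial potentials.

### 2.3 Notation

We write
$$L=\log N,\qquad\ell=\log\log N,\qquad\eta=L^3/N .$$
Constants $c,C$ depend only on $K$ and $\kappa$, and $N$ is large. An event has *overwhelming probability* if it fails with probability at most $e^{-cL^2}$. We write $\|A\|$ for the operator norm, $\langle A\rangle=N^{-1}\operatorname{Tr}A$ and $\operatorname{Im}A=(A-A^*)/2\mathrm i$. When $E$ is fixed, we abbreviate $\mathfrak m=\mathfrak m(E)$ and $\rho=\rho(E)$.

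We use two standard consequences of functional inequalities [1, 3]. A Poincaré inequality with constant $a$ gives exponential concentration of Lipschitz functions. It also gives, for $p\ge2$,
$$\|F-\mathbb EF\|_{L^p}\le Cp\sqrt a\,\big\|\,\|\nabla F\|_2\big\|_{L^p}.\tag{2.1}$$
Under the corresponding logarithmic Sobolev inequality, the factor $p$ improves to $\sqrt p$.

## 3. Main technical inputs to proof of Theorem 2.1

Assumptions (A) and (B) are in force from now on. Define the smoothed counting functions
$$n_y(x)=\sum_j\Big(\frac12+\frac1\pi\arctan\frac{x-\lambda_j}y\Big),\qquad F_E=n_\eta(E).$$
The first input removes the smoothing. Let
$$\Xi_E=\sup_{|x-E|\le\eta}\Big|n(x)-F_E+\frac{N\eta}\pi\operatorname{Re}\mathfrak m-N\rho\,(x-E)\Big| .$$

**Proposition 3.1.** *For $E\in I_\kappa$ and $\ell\le u\le L$,*
$$\mathbb P(\Xi_E>Cu\ell^2)\le e^{-u^2/2}+e^{-cL^2}.$$
*In particular, $\|\Xi_E\|_{L^2}\le C\ell^3$.*

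The second input describes the fluctuations of $F_E$. In Section 4 we construct $\sigma$-algebras $\mathcal F_t$ that increase as $t$ decreases to $0$. Write $\mathbb E_t=\mathbb E[\,\cdot\,|\mathcal F_t]$. For a small constant $t_0>0$, set
$$X_E=\mathbb E_{t_0}F_E-\mathbb EF_E,\qquad M_E(t)=\mathbb E_tF_E-\mathbb E_{t_0}F_E,\qquad M_E=M_E(0).$$
Thus $F_E-\mathbb EF_E=X_E+M_E$.

**Proposition 3.2.** *Let $E,E'\in I_\kappa$, $\delta=|E-E'|$ and $\varepsilon_t=t^{1/3}+L^{-2}$.*

*(i) For $2\le p\le cL$ we have $\|X_E\|_{L^p}\le Cp\sqrt P$. Under (B′), the bound is $C\sqrt{pP}$.*

*(ii) The martingales $M_E(t)$ and $M_{E'}(t)$ are continuous. Their covariation has a density $q_t(E,E')$ bounded by $N^2$. With overwhelming probability, for almost every $t\le t_0$,*
$$q_t(E,E)=\frac{1+O(\varepsilon_t)}{\beta\pi^2\,\big(t+\eta/(\pi\rho(E))\big)},\tag{3.1}$$
$$|q_t(E,E')|\le\frac C{t+\eta}\Big(\frac{(t+\eta)^2}{\delta^2}+\varepsilon_t\Big),\tag{3.2}$$
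$$|q_t(E,E')-q_t(E,E)|\le\frac C{t+\eta}\Big(\frac\delta{t+\eta}+\varepsilon_t\Big).\tag{3.3}$$

## 4. Martingale representation

Let $B_t$ be a Brownian motion in $\mathcal M$ with covariance $\sigma^2t$, independent of $H$. Set
$$Y_t=H+B_t,\qquad\mathcal F_t=\sigma(Y_s:s\ge t),\qquad A_t=\mathbb E_tH .$$
Time runs downward from $T=1/(2K)$ to $0$, and $A_0=H$. Given $\mathcal F_t$, the matrix $H$ has density proportional to
$$\exp\Big(-\frac1{\sigma^2}\Big[V(h)+\frac{\|h-Y_t\|_2^2}{2t}\Big]\Big).\tag{4.1}$$
For a Lipschitz function $F=F(H)$, define
$$D_tF=\frac{\operatorname{Cov}_t(F,H)}{\sigma^2t}\in\mathcal M,\qquad\Gamma_t=\frac{\operatorname{Cov}_t(H)}{\sigma^2t}:\mathcal M\to\mathcal M .$$
By (4.1), $D_tF$ is the gradient of $\mathbb E_tF$ as a function of $Y_t$.

Given $H$, the process $Y$ run downward is a Brownian bridge to $H$. Projecting its drift onto $\mathcal F_t$ shows that $dW=dY-t^{-1}(A_t-Y_t)\,|dt|$ defines a Brownian motion with covariance $\sigma^2$ for our filtration. Since $\mathbb E_tF$ is a martingale and a smooth function of $(t,Y_t)$, Itô's formula gives
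$$d\,\mathbb E_tF=\operatorname{Tr}(D_tF\,dW),\qquad dA=\Gamma_t\,dW .\tag{4.2}$$

**Lemma 4.1.** *Let $t\le T$ and let $F$ be Lipschitz.*

*(a) We have $(1+Kt)^{-1}\le\Gamma_t\le(1-Kt)^{-1}$ and $\|D_tF\|_2\le2\operatorname{Lip}F$.*

*(b) We have*
$$\|D_tF-\mathbb E_t\nabla F\|_2\le C\int_0^t\mathbb E_t\|\mathbb E_s\nabla F\|_2\,ds.$$

*(c) For $p\ge2$,*
$$\|\mathbb E_tF-\mathbb EF\|_{L^p}\le Cp\sqrt P\,\big\|\sigma\|D_tF\|_2\big\|_{L^p}.$$
*Under (B′), the factor $p$ may be replaced by $\sqrt p$.*

**Proof.** The Hessian of the bracket in (4.1) lies between $t^{-1}-K$ and $t^{-1}+K$. So (4.1) satisfies a Poincaré inequality with constant $\sigma^2t/(1-Kt)$. This gives both upper bounds in (a). The lower bound is the Cramér–Rao inequality.

Integration by parts in (4.1) gives
$$\mathbb E_t\nabla F=D_tF+\sigma^{-2}\operatorname{Cov}_t(F,\nabla V).$$
For a unit vector $e\in\mathcal M$, the function $\partial_eV$ is $K$-Lipschitz. By (4.2) and (a),
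$$\sigma^{-2}|\operatorname{Cov}_t(F,\partial_eV)|=\Big|\mathbb E_t\int_0^t\operatorname{Tr}(D_sF\,D_s\partial_eV)\,ds\Big|\le2K\int_0^t\mathbb E_t\|D_sF\|_2\,ds .$$
Hence
$$\|D_tF-\mathbb E_t\nabla F\|_2\le2K\int_0^t\mathbb E_t\|D_sF\|_2\,ds.$$
Gronwall's inequality for the function $s\mapsto\mathbb E_t\|D_sF\|_2$ now yields (b).

By tensorization, $Y_t$ satisfies the same functional inequality as $H$, with $P+t$ in place of $P$. So (c) follows from (2.1). ∎

Let $m_t(z)=\langle(A_t-z)^{-1}\rangle$. For an orthonormal basis $(e_a)$ of $\mathcal M$, set
$$\mathcal S_t[G]=\sigma^2\sum_{a,b}(\Gamma_t^2)_{ab}\,e_aGe_b.$$

**Lemma 4.2.** *Let $z_t$ be an adapted $C^1$ path in the upper half-plane, and let $G=(A_t-z_t)^{-1}$. Then*
$$dG=-G\,dA\,G+G\big(\mathcal S_t[G]-\partial_tz_t\big)G\,|dt|,\tag{4.3}$$
$$\|\mathcal S_t[G]-m_t(z_t)\|\le Ct\Big(\frac{\operatorname{Im}m_t(z_t)}{\operatorname{Im}z_t}\Big)^{1/2}+\frac1{N\operatorname{Im}z_t}.\tag{4.4}$$

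**Proof.** Equation (4.3) is Itô's formula. For (4.4), first note that
$$\sigma^2\sum_ae_aGe_a=\langle G\rangle+\mathbf 1_{\beta=1}G^{\mathsf T}/N.$$
The operator $\Gamma_t^2-1$ has norm at most $Ct$. Write $G=\sum_jg_j\mathbf u_j\mathbf u_j^*$. For a unit vector $\mathbf v$, Bessel's inequality gives $\sum_a|\mathbf v^*e_a\mathbf u_j|^2\le1$. Hence, for unit vectors $\mathbf v,\mathbf v'$,
$$\sigma^2\Big|\sum_{a,b}(\Gamma_t^2-1)_{ab}\,\mathbf v^*e_aGe_b\mathbf v'\Big|\le Ct\sigma^2\sum_j|g_j|\le Ct\langle G^*G\rangle^{1/2}.$$
Finally, $\langle G^*G\rangle=\operatorname{Im}m_t(z_t)/\operatorname{Im}z_t$. ∎

## 5. Local law and regularity of the density of states

Fix $E\in I_\kappa$. The Stieltjes transform $m$ of any probability measure satisfies
$$|m(z')-m(z)|\le2|z'-z|\,\frac{\operatorname{Im}m(z)}{\operatorname{Im}z}\qquad\text{if }|z'-z|\le\tfrac12\operatorname{Im}z .\tag{5.1}$$

### 5.1 Characteristics

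A *characteristic* is a solution of $\partial_sz_s=m_s(z_s)$ in the upper half-plane. We write $w_s=m_s(z_s)$ and $y_s=\operatorname{Im}z_s$, so that $\partial_sy_s=\operatorname{Im}w_s$.

**Lemma 5.1.** *(a) Let $t\le T$ and $u\ge\ell$. Let $z_t$ be $\mathcal F_t$-measurable with $N^{-1}\le y_t\le N^2$. With probability at least $1-e^{-u^2}$, the characteristic started from $z_t$ satisfies*
$$|w_s-w_r|\le\frac{Cu}{Ny_s}+C\int_s^r\tau\Big(\frac{\operatorname{Im}w_\tau}{y_\tau}\Big)^{3/2}d\tau\tag{5.2}$$
*for all $s\le r\le t$ with $y_s\ge1/N$.*

*(b) With overwhelming probability, (5.2) holds with $u=L$ for all characteristics and all $s\le r\le T$ such that $|z_s-E|\le N$ and $y_s\ge2/N$.*

**Proof.** By Lemma 4.2, $w_s$ is a martingale plus a drift of size at most
$$Cs\Big(\frac{\operatorname{Im}w_s}{y_s}\Big)^{3/2}+\frac{\operatorname{Im}w_s}{Ny_s^2}.$$
The martingale has quadratic variation rate at most
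$$\frac{C\sigma^2\|G^2\|_2^2}{N^2}\le \frac{C\operatorname{Im}w_s}{N^2y_s^3}.$$
Since $\operatorname{Im}w_s\,ds=dy_s$, the second part of the drift integrates to at most $1/(Ny_s)$. For the same reason, the quadratic variation accumulated above height $y$ is at most $C(Ny)^{-2}$. Apply the exponential martingale inequality up to the time at which $y_s$ reaches $2^k/N$, for each of the $O(L)$ relevant values of $k$. This proves (a).

Every characteristic in (b) extends up to time $T$, with $|z_T-E|\le2N$. By Cauchy–Schwarz, any two characteristics satisfy
$$|\partial_s\log|z_s-z_s'||\le\tfrac12\partial_s\log(y_sy_s').$$
Hence $|z_s-z_s'|\le CN^2|z_T-z_T'|$ while both stay above height $1/N$. So (b) follows from (a) and a union bound over a net of starting points of mesh $N^{-20}$. ∎

For the rest of this section we work on the event in (b). It has the following consequence, for a constant $C_1$ depending only on $K$.

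Let $|z-E|\le N$ and $\operatorname{Im}z\ge\eta/2$, and put $v=\operatorname{Im}m_s(z)$. Suppose that $sv\le4\operatorname{Im}z$. Then the characteristic with $z_s=z$ satisfies
$$|w_t-w_s|\le C_1\Big(\sqrt t+\frac L{N\operatorname{Im}z}\Big)\tag{5.3}$$
for every $t\in[s,T]$ at which the right side is less than $v/2$.

Indeed, as long as $|w_\tau-w_s|\le v/2$, we have
$$y_\tau\ge\operatorname{Im}z+(\tau-s)v/2\ge\tau v/4.$$
Then $\operatorname{Im}w_\tau/y_\tau\le6/\tau$, so the integral in (5.2) is $O(\sqrt t)$. The claim follows by continuity.

**Lemma 5.2.** *There is $C_0$, depending only on $K$, such that $\operatorname{Im}m_s(x+\mathrm iy)\le C_0$ whenever $s\le T$, $|x-E|\le N/2$ and $y\ge\max\{C_0s,\eta/2\}$.*

**Proof.** Otherwise, increase $y$ until $\operatorname{Im}m_s(x+\mathrm iy)=C_0$. This happens at some $y\le1/C_0$. For $C_0$ large, (5.3) applies up to time $T$. Thus $\operatorname{Im}w_\tau\ge C_0/2$ on $[s,T]$, and $y_T\ge C_0T/2$. But $\operatorname{Im}w_T\le1/y_T$, which is a contradiction if $C_0^2>4/T$. ∎

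### 5.2 Stability

The constants in the next lemma do not depend on $t$.

**Lemma 5.3.** *Let $\nu$ be a probability measure with Stieltjes transform $m$, and let $t>0$. For $j=1,2$, suppose that $\operatorname{Im}w_j\ge\kappa$ and $|m(E+tw_j)-w_j|\le\varepsilon$. Suppose also that $\nu([x-y,x+y])\le2C_0y$ for $x=E+t\operatorname{Re}w_j$ and all $y\ge C_0t$. If $\varepsilon\le c$, then $|w_1-w_2|\le C\varepsilon$.*

**Proof.** Let $g_j(x)=(x-E-tw_j)^{-1}$ and $J=t\int g_1g_2\,d\nu$. Subtracting the two equations gives $|w_1-w_2|\,|1-J|\le2\varepsilon$. So we may assume $|J|\ge1/2$.

A dyadic decomposition gives $\int|g_j|^{3/2}d\nu\le Ct^{-1/2}$. By Hölder's inequality,
$$\frac1{2t}\le\int|g_1g_2|\,d\nu\le\Big(\int|g_1g_2|^{3/4}d\nu\Big)^{4/5}\Big(\int|g_1g_2|^2d\nu\Big)^{1/5}.$$
Therefore $\int|g_1g_2|^2d\nu\ge ct^{-3}$. We also have
$$t\int|g_j|^2d\nu=\frac{\operatorname{Im}m(E+tw_j)}{\operatorname{Im}w_j}\le1+\frac\varepsilon\kappa,\qquad|g_1-\bar g_2|\ge2\kappa t|g_1g_2| .$$
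It follows that
$$\operatorname{Re}(1-J)=1-\frac t2\int(|g_1|^2+|g_2|^2)\,d\nu+\frac t2\int|g_1-\bar g_2|^2d\nu\ge c'-\frac\varepsilon\kappa ,$$
where $c'>0$ depends only on $\kappa$ and $C_0$. ∎

### 5.3 The local law

For a small constant $r_0>0$, define the convex set
$$\mathcal D=\{(s,z):s\ge0,\ s+|z-E|\le r_0,\ 2\operatorname{Im}z\ge\eta+\pi\rho s\}.$$

**Proposition 5.4.** *We have $|\mathfrak m|\le C$. With overwhelming probability, for all $(s,z)\in\mathcal D$,*
$$|m_s(z)-\mathfrak m|\le C\Big((s+|z-E|)^{1/3}+N^{-1/12}+\frac L{N\operatorname{Im}z}\Big).\tag{5.4}$$

**Proof.** Let $z_*=E+\mathrm iN^{-1/4}$ and $w_*=m_0(z_*)$. As a function of $H$, $w_*$ is $1$-Lipschitz. By (B), $|w_*-\mathfrak m|\le N^{-1/3}$ with overwhelming probability.

Apply (5.3) from $(0,z_*)$ up to a small constant time $t_1$. Then $y_{t_1}\ge\kappa t_1$, so $|w_{t_1}|\le1/(\kappa t_1)$. Hence $|\mathfrak m|\le C$.

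Now let $(s,z)\in\mathcal D$, and suppose that $w=m_s(z)$ satisfies $|w-\mathfrak m|\le\pi\rho/2$. Then $\operatorname{Im}w\ge\kappa$ and $s\operatorname{Im}w\le3\operatorname{Im}z$. Put
$$t=(s+|z-E|+N^{-1/4})^{2/3},\qquad\varepsilon=\sqrt t+\frac L{N\operatorname{Im}z}.$$
By (5.3), the characteristic through $(s,z)$ satisfies $m_t(z_t)=w+O(\varepsilon)$ and
$$z_t=z+(t-s)w+O(t\varepsilon)=E+tw+O(t\varepsilon).$$
For $r_0$ small, (5.1) then gives $m_t(E+tw)=w+O(\varepsilon)$.

The same argument from $(0,z_*)$, with the same $t$, gives $m_t(E+tw_*)=w_*+O(\varepsilon)$. Lemma 5.2 supplies the mass bound required in Lemma 5.3. Therefore $|w-w_*|\le C\varepsilon$, which is (5.4).

For $r_0$ small, the right side of (5.4) is less than $\pi\rho/4$. Since $\mathcal D$ is connected and contains $(0,z_*)$, the assumption on $w$ holds throughout $\mathcal D$. ∎

Taking expectations in (5.4), we obtain
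$$|\mathfrak m(E')-\mathfrak m(E)|\le C\big(|E'-E|^{1/3}+N^{-1/12}\big)\qquad\text{for }|E'-E|\le r_0/2 .\tag{5.5}$$

## 6. Microscopic scales: proof of Proposition 3.1

The factor $L$ in (5.4) is too large for Theorem 2.1. We remove it by following one well-chosen characteristic.

Let $t=L^4/N$ and $y_*=C_2u\ell/N$, where $C_2$ is a large constant. Fix $z=x+\mathrm iy$ with $|x-E|\le\eta$ and $y_*\le y\le\eta$. We work on the $\mathcal F_t$-measurable event that (5.4) holds at time $t$.

On the disc of radius $\pi\rho t/4$ around $z+t\mathfrak m$, we have $m_t=\mathfrak m+O(L^{-3})$. By Cauchy's estimate, $\omega\mapsto z+tm_t(\omega)$ is a contraction of the concentric disc of half the radius. Its fixed point is $\mathcal F_t$-measurable, and we take it as the starting point $z_t$. Thus
$$z_t=z+tw_t,\qquad w_t=\mathfrak m+O(L^{-3}).$$

Apply Lemma 5.1(a). As long as $|z_s-z-sw_t|\le y/4$ and $|w_s-w_t|\le\kappa$, we have $y_s\ge c(y+s)$ and $\operatorname{Im}w_s\le C$. Then (5.2) and its integral give
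$$|w_s-w_t|\le\frac{Cu}{N(y+s)}+C\sqrt t,\qquad|z_s-z-sw_t|\le\frac{Cu\ell}N .$$
For $C_2$ large, these bounds improve on the assumed ones, so they hold down to $s=0$. By (5.1), and since $L^{-3}\le1/(Ny)$, we conclude that
$$|m_0(z)-\mathfrak m|\le\frac{Cu\ell}{Ny}.\tag{6.1}$$

Take a union bound over a grid of mesh $1/N$, which has $O(L^6)$ points, and use (5.1) again. Then (6.1) holds on the whole rectangle, outside an event of probability at most $e^{-u^2/2}+e^{-cL^2}$.

We have $n_y(x)=-\pi^{-1}\operatorname{Im}\operatorname{Tr}\log(H-x-\mathrm iy)$. Integrating first horizontally and then vertically,
$$n_{y_*}(x)-F_E=\frac N\pi\operatorname{Im}\int_{E+\mathrm i\eta}^{x+\mathrm iy_*}m_0(z)\,dz=N\rho\,(x-E)-\frac{N\eta}\pi\operatorname{Re}\mathfrak m+O(u\ell^2).$$
Finally, we use the elementary inequality
$$\Big|\arctan\frac ya-\frac{ay}{a^2+y^2}\Big|\le\frac{Cy^2}{a^2+y^2},$$
with $a=x-\lambda_j$ and $y=y_*$. Summing over $j$ gives
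$$|n(x)-n_{y_*}(x)|\le CNy_*|m_0(x+\mathrm iy_*)|\le Cu\ell .$$
This proves the tail bound. The $L^2$ bound follows because $\Xi_E\le CN$. ∎

## 7. Calculation of variance: proof of Proposition 3.2

### 7.1 Conditional expectation of the resolvent

Let $\mathcal G$ be the event that (5.4) holds on $\mathcal D$, and let $b_t=\mathbb P(\mathcal G^c|\mathcal F_t)$. This is a martingale. By Doob's inequality, $\sup_tb_t\le e^{-cL^2}$ with overwhelming probability. If (5.4) fails at time $t$, then $b_t=1$.

Choose $t_0$ to be a sufficiently small multiple of $r_0$. For $|z-E|\le t_0$, $\operatorname{Im}z\ge\eta$ and $t\le t_0$, define
$$R_t(z)=(A_t-z-t\mathfrak m)^{-1},\qquad\varepsilon(t,z)=t^{1/3}+L\big(|z-E|^{1/3}+N^{-1/12}\big)+\frac L{N\operatorname{Im}z}.$$
Note that $R_0(z)$ is the resolvent of $H$. The Ward identity and (5.4) give
$$\sigma\|R_t(z)\|_2\le C(t+\operatorname{Im}z)^{-1/2}+N^Cb_t .\tag{7.1}$$

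**Proposition 7.1.** *Let $0\le s\le t\le t_0$ and $\varepsilon(t,z)\le2$. Almost surely, for all unit vectors $\mathbf v$,*
$$\big|\mathbf v^*\big(\mathbb E_tR_s(z)-R_t(z)\big)\mathbf v\big|\le C\varepsilon(t,z)\,\mathbf v^*\operatorname{Im}R_t(z)\,\mathbf v+2Nb_t .$$

**Proof.** Let $z_\tau=z+\tau\mathfrak m$ and $y_\tau=\operatorname{Im}z_\tau$. Let $e(\tau)$ be the right side of (5.4) at $(\tau,z_\tau)$. Since $y_\tau\ge c(\operatorname{Im}z+\tau)$,
$$\int_0^t\frac{e(\tau)}{y_\tau}\,d\tau\le C\varepsilon(t,z).$$

Starting at time $t$, stop the process when $|m_\tau(z_\tau)-\mathfrak m|\ge2e(\tau)$. Call the stopped resolvent $\tilde R_\tau$. Before stopping, (4.4) gives $\|\mathcal S_\tau[R_\tau]-\mathfrak m\|\le Ce(\tau)$. The Ward identity gives
$$|R_\tau\mathbf v|\,|R_\tau^*\mathbf v|=\frac{\mathbf v^*\operatorname{Im}R_\tau\mathbf v}{y_\tau}.$$
Taking conditional expectations in (4.3), we find
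$$\big|\mathbf v^*(\mathbb E_t\tilde R_s-R_t)\mathbf v\big|\le C\int_s^t\frac{e(\tau)}{y_\tau}\,\mathbf v^*\,\mathbb E_t\operatorname{Im}\tilde R_\tau\,\mathbf v\,d\tau .$$
Taking imaginary parts and applying Gronwall's inequality shows that $\mathbb E_t\operatorname{Im}\tilde R_\tau\le C\operatorname{Im}R_t$. We insert this bound in the integral.

Stopping occurs only on $\mathcal G^c$, and all the resolvents have norm at most $N$. So replacing $\tilde R_s$ by $R_s$ costs at most $2Nb_t$. ∎

To pass to Hilbert–Schmidt norms, we use the following fact. If $X$ is Hermitian and $-Q\le X\le Q$, then $\|X\|_2\le\|Q\|_2$. This is seen by working in an eigenbasis of $X$.

### 7.2 Quadratic variation

Take $z=E+\mathrm i\eta$, and write $R_t=R_t(z)$ and $z_t=z+t\mathfrak m$. Then $\varepsilon(t,z)\le C\varepsilon_t$ and $\nabla F_E=-\pi^{-1}\operatorname{Im}R_0$. Proposition 7.1 and (7.1) give
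$$\sigma\big\|\mathbb E_t\nabla F_E+\pi^{-1}\operatorname{Im}R_t\big\|_2\le C\varepsilon_t(t+\eta)^{-1/2}+N^Cb_t .$$
In particular, $\sigma\|\mathbb E_s\nabla F_E\|_2\le C(s+\eta)^{-1/2}+N^Cb_s$. We insert this in Lemma 4.1(b), using $\mathbb E_tb_s=b_t$ and $\int_0^t(s+\eta)^{-1/2}ds\le2t(t+\eta)^{-1/2}$. The result is
$$\sigma\big\|D_tF_E+\pi^{-1}\operatorname{Im}R_t\big\|_2\le C\varepsilon_t(t+\eta)^{-1/2}+N^Cb_t .\tag{7.2}$$

By Lemma 4.1(a), we always have $\sigma\|D_tF_E\|_2\le N$. By (7.1) and (7.2), we have $\sigma\|D_{t_0}F_E\|_2\le C$ with overwhelming probability. The $L^p$ norm of this quantity is therefore bounded for $p\le cL$. Part (i) now follows from Lemma 4.1(c).

By (4.2), $q_t(E,E')=\sigma^2\operatorname{Tr}(D_tF_E\,D_tF_{E'})$. Let primes denote the objects attached to $E'$. By (7.2), with overwhelming probability and for almost every $t$,
$$q_t(E,E')=\frac{\sigma^2}{\pi^2}\operatorname{Tr}(\operatorname{Im}R_t\operatorname{Im}R_t')+O\Big(\frac{\varepsilon_t}{t+\eta}\Big).$$

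For $E'=E$, the main term equals
$$\frac1{\beta\pi^2}\Big(\frac{\operatorname{Im}m_t(z_t)}{\eta+\pi\rho t}-\operatorname{Re}\partial_zm_t(z_t)\Big).$$
On the disc of radius $\frac12\operatorname{Im}z_t$ around $z_t$, (5.4) gives $m_t=\mathfrak m+O(\varepsilon_t)$. Hence $\operatorname{Im}m_t(z_t)=\pi\rho+O(\varepsilon_t)$, and $\partial_zm_t(z_t)=O(\varepsilon_t/(t+\eta))$ by Cauchy's estimate. This proves (3.1).

For $\delta\le C(t+\eta)$, the bound (3.2) follows from (3.1) and Cauchy–Schwarz. For larger $\delta$, every eigenvalue of $A_t$ is at distance at least $\delta/4$ from $z_t$ or from $z_t'$. Therefore
$$\operatorname{Tr}(\operatorname{Im}R_t\operatorname{Im}R_t')\le\frac{C(t+\eta)}{\delta^2}\operatorname{Tr}(\operatorname{Im}R_t+\operatorname{Im}R_t')\le\frac{CN(t+\eta)}{\delta^2}.$$
This proves (3.2).

For $\delta\ge t+\eta$, the bound (3.3) also follows from Cauchy–Schwarz. For smaller $\delta$, (5.5) gives $|z_t-z_t'|\le\delta+Ct\varepsilon_t$. The resolvent identity gives
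$$\|R_t-R_t'\|_2\le\frac{C|z_t-z_t'|}{t+\eta}\,\|R_t\|_2.$$
Together with (7.1), this proves (3.3). ∎

## 8. Proofs of Theorems 2.1–2.3

### 8.1 Reduction to the martingale

We integrate (3.2) over $t\le\delta$, and (3.1) and (3.3) over $t\ge\delta$. Since $\int_0^{t_0}\varepsilon_t(t+\eta)^{-1}dt\le C$, with overwhelming probability
$$\int_0^{t_0}q_t(E,E')\,dt=\frac1{\beta\pi^2}\log\frac1{\min\{\delta,1\}+\eta}+O(1).\tag{8.1}$$
In particular, the quadratic variation of $M_E$ is $v_N+O(\ell)$, where $v_N=L/(\beta\pi^2)$.

Let $E\in I_\kappa$. By Proposition 3.1, for all $|x-E|\le\eta$,
$$n(x)-\mathbb E\,n(E)=X_E+M_E+N\rho\,(x-E)+O(\Xi_E+\ell^3).\tag{8.2}$$
Let $i$ be an integer with $|i-\mathbb E\,n(E)|\le1$. Taking expectations in (8.2) shows that $|\gamma_i-E|\le C\ell^3/N$.

We claim that $|X_E|+|M_E|+\Xi_E\le3L^2$, outside an event of probability $O(N^{-D})$ for every $D$. For $X_E$, use Proposition 3.2(i) with $p=cL$ and Markov's inequality. For $M_E$, use (8.1) and the exponential martingale inequality. For $\Xi_E$, use Proposition 3.1.

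When this bound holds, (8.2) gives $n(E-\eta)<i<n(E+\eta)$, because $N\eta=L^3$. So we may take $x=\lambda_i$ in (8.2). The spectrum is almost surely simple, so $n(\lambda_i)=i$, and we obtain
$$N\rho(E)(\lambda_i-\gamma_i)=-M_E-X_E+O(\Xi_E+\ell^3).\tag{8.3}$$

The exceptional event contributes $o(1)$ in $L^2$. Indeed, $|X_E|,|M_E|\le N$. Also, $\lambda_i$ is $1$-Lipschitz with median within $2\eta$ of $\gamma_i$, so $\|\lambda_i-\gamma_i\|_{L^4}\le C$ by (2.1).

### 8.2 Proofs of Theorems 2.1 and 2.2

By the Dambis–Dubins–Schwarz theorem, $M_E=\mathsf B(\tau)$. Here $\mathsf B$ is a standard Brownian motion, and the stopping time $\tau\le N^2$ is the quadratic variation of $M_E$. By (8.1),
$$\mathbb E\,(M_E-\mathsf B(v_N))^2=\mathbb E|\tau-v_N|\le C\ell .$$
We also have $\|X_E\|_{L^2}\le C\sqrt P$ and $\|\Xi_E\|_{L^2}\le C\ell^3$. Theorem 2.1 now follows from (8.3) with $E=\gamma_i$, and from (8.2) with $x=E$.

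For Theorem 2.2, apply the same argument to a linear combination of the martingales $M_{\gamma_{i_a}}$. Its quadratic variation is given by (8.1), where replacing $\eta$ by $1/N$ costs $O(\ell)$. ∎

### 8.3 Proof of Theorem 2.3

Let $\mathcal E\subset I_\kappa$ be any set of at most $N$ energies. Proposition 3.2(i) with $p=cL$ gives
$$\mathbb E\max_{\mathcal E}|X_E|\le C\sqrt{PL}=o(L).$$
Proposition 3.1 with $u=2\sqrt L$ gives $\max_{\mathcal E}\Xi_E=o(L)$ in probability. By (8.3), it therefore suffices to study the maximum of $M_E$. Put
$$\mu_N=\sqrt{2v_NL}=\frac1\pi\sqrt{\frac2\beta}\,L .$$

*Upper bound.* By (8.1) and the exponential martingale inequality,
$$\mathbb P\Big(\max_{\mathcal E}|M_E|>x\Big)\le2N\exp\Big(-\frac{x^2}{2(v_N+C\ell)}\Big)+e^{-cL^2}.$$
Since $|M_E|\le N$, this gives
$$\mathbb E\Big(\max_{\mathcal E}|M_E|-\mu_N\Big)_+=o(L).\tag{8.4}$$
We take $\mathcal E$ to be the set of $\gamma_i$ in $I$.

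*Lower bound.* Let $\mathcal E=\{E_1,\dots,E_J\}$ be a grid of spacing $L^2\eta$ in the middle half of $I$. Put $\delta_{jk}=|E_j-E_k|$, and define the positive semidefinite matrices
$$c_t(j,k)=\frac1{\beta\pi^2}\,\frac{L^2t}{L^2t^2+\delta_{jk}^2}\,\mathbf 1\{L\eta\le t\le1/L\}.$$
Let $\zeta_t$ be a centered Gaussian vector with covariance $\int_0^tc_s\,ds$. The vector $\sqrt\beta\,\pi\zeta_{t_0}$ has covariance
$$\frac12\log\frac{1+\delta_{jk}^2}{L^4\eta^2+\delta_{jk}^2}=\log J-\log_+|j-k|+O(1).$$
By [10, Theorem 1.2], a centered Gaussian vector with such a covariance has expected maximum $\sqrt2\log J+O(\log\log J)$. Hence $\mathbb E\max_j\zeta_{t_0}(j)=\mu_N+O(\ell)$.

For a symmetric matrix $Q$, write $d_{jk}(Q)=Q_{jj}+Q_{kk}-2Q_{jk}$. We claim that with overwhelming probability
$$d_{jk}(q_t)\ge d_{jk}(c_t)-\frac{C(L^{-1}+\varepsilon_t)}t\,\mathbf 1\{L\eta\le t\le1/L\}.\tag{8.5}$$
We always have $d_{jk}(q_t)\ge0$, so we need only consider $L\eta\le t\le1/L$. If $\delta_{jk}\le\sqrt L\,t$, then $d_{jk}(c_t)\le C/(Lt)$ and the claim follows. Otherwise it follows from (3.1), (3.2) and the bound $d_{jk}(c_t)\le2/(\beta\pi^2t)$. The error term in (8.5) has bounded integral in $t$.

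Let $\theta=\sqrt L$ and $\Phi(x)=\theta^{-1}\log\sum_je^{\theta x_j}$. Then $0\le\Phi(x)-\max_jx_j\le L/\theta$. With the probability weights $a_j=\partial_j\Phi$,
$$\sum_{j,k}Q_{jk}\,\partial_j\partial_k\Phi=\frac\theta2\sum_{j,k}a_ja_k\,d_{jk}(Q).$$
Let $\Psi(t,x)=\mathbb E\,\Phi(x+\zeta_t)$ and $M(t)=(M_{E_j}(t))_j$. Itô's formula and (8.5) give
$$\mathbb E\,\Phi(M(0))-\mathbb E\,\Phi(\zeta_{t_0})=\frac12\,\mathbb E\int_0^{t_0}\sum_{j,k}(q_t-c_t)_{jk}\,\partial_j\partial_k\Psi(t,M(t))\,dt\ge-C\theta .$$
Therefore $\mathbb E\max_{\mathcal E}M_E\ge\mu_N-C\sqrt L$. Together with (8.4), this shows that $\mathbb E|\max_{\mathcal E}M_E-\mu_N|=o(L)$.

For each $E\in\mathcal E$, apply (8.3) with $i=\lfloor\mathbb E\,n(E)\rfloor$. Then $\gamma_i\in I$, and $\rho(\gamma_i)=\rho(E)+o(1)$ by (5.5). This proves the lower bound. ∎

## 9. Mesoscopic statistics: proof of Theorem 2.4

Constants may now depend on $f$ and $\alpha$. Let $r=N^{-\alpha}$, $\mathfrak a=\min\{\alpha,1-\alpha\}/100$ and $F=\operatorname{Tr}f((H-E)/r)$. Then $\nabla F=h(H)$, where $h(x)=r^{-1}f'((x-E)/r)$.

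We omit errors of size $O(N^{-10}+N^Cb_t)$. They are preserved by conditional expectations and do not affect the limit.

For a large $k$, choose an almost analytic extension $\tilde h$ supported in $|z-E|\le Cr$, with $|\bar\partial\tilde h(z)|\le Cr^{-2}(|\operatorname{Im}z|/r)^k$. Let $\mathsf P_y$ be the Poisson kernel. By the Helffer–Sjöstrand formula and harmonic extension,
$$h_t(x):=\frac2\pi\operatorname{Re}\int_{\operatorname{Im}z>0}\frac{\bar\partial\tilde h(z)}{x-z-t\mathfrak m}\,d^2z=(h*\mathsf P_{\pi\rho t})(x-t\operatorname{Re}\mathfrak m),\qquad h_0=h .$$

For $k$ large, the region $\operatorname{Im}z\le rN^{-\mathfrak a}$ is negligible. On the rest of the support,
$$\varepsilon(t,z)\le t^{1/3}+N^{-\mathfrak a},\qquad\operatorname{Im}R_t(z)\le\frac{Cr}{\operatorname{Im}z}\,Q_t,\qquad\text{where } Q_t=\operatorname{Im}R_t(E+\mathrm ir).$$
Proposition 7.1 therefore gives
$$\pm\big(\mathbb E_th(H)-h_t(A_t)\big)\le C(t^{1/3}+N^{-\mathfrak a})\,Q_t .\tag{9.1}$$
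Since $\int h=0$, we have $|(h*\mathsf P_y)(E+x)|\le Cr/(x^2+(y+r)^2)$. Thus
$$\pm h_t(A_t)\le\frac{Cr}{r+t}\,Q_t .\tag{9.2}$$

Let $t_1=r^{3/4}$. For $t\le t_1$, the right side of (9.1) is at most $CN^{-\mathfrak a}Q_t$. For $t\ge t_1$, we use (9.1) and (9.2) at time $t_1$, followed by Proposition 7.1:
$$\pm\mathbb E_th(H)=\pm\mathbb E_t\mathbb E_{t_1}h(H)\le CN^{-\mathfrak a}\,\mathbb E_tQ_{t_1}\le CN^{-\mathfrak a}Q_t .$$
By (7.1), for all $t\le t_0$,
$$\sigma\|\mathbb E_t\nabla F\|_2\le C\Big(\frac r{r+t}+N^{-\mathfrak a}\Big)(r+t)^{-1/2}.$$
Lemma 4.1(b) then gives $\sigma\|D_tF-\mathbb E_t\nabla F\|_2\le CN^{-\mathfrak a}$. Altogether,
$$\sigma\big\|D_tF-h_t(A_t)\mathbf 1_{t\le t_1}\big\|_2\le CN^{-\mathfrak a}(r+t)^{-1/2}.$$

By Lemma 4.1(c), $\operatorname{Var}(\mathbb E_{t_0}F)\le CPN^{-2\mathfrak a}\to0$. With overwhelming probability, the martingale $\mathbb E_tF-\mathbb E_{t_0}F$ has quadratic variation
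$$\int_0^{t_1}\sigma^2\operatorname{Tr}h_t(A_t)^2\,dt+o(1)=\frac2\beta\int_0^{t_1/r}\!\!\int(f'*\mathsf P_{\pi\rho\tau})^2\,d\nu_\tau\,d\tau+o(1).$$
Here $t=r\tau$, and $\nu_\tau$ places mass $1/(Nr)$ at each eigenvalue of $(A_t-E-t\operatorname{Re}\mathfrak m)/r$.

Pass to a subsequence along which $\rho$ converges. For fixed $\tau$ and $\operatorname{Im}\zeta>\pi\rho\tau$, (5.4) gives
$$\int\operatorname{Im}\frac1{x-\zeta}\,d\nu_\tau(x)=\pi\rho+o(1).$$
By uniqueness of the Herglotz representation, $\nu_\tau$ converges vaguely to $\rho\,dx$. Moreover, $\int(1+x^2)^{-1}d\nu_\tau$ is bounded, and the integrand is $O(x^{-4})$. By (9.2) and (7.1), the inner integral is at most $C(1+\tau)^{-3}$.

By dominated convergence, the quadratic variation converges in probability to
$$\frac2{\beta\pi}\int_0^\infty\|f'*\mathsf P_y\|_{L^2}^2\,dy=\frac1{2\beta\pi^2}\int|\xi|\,|\hat f(\xi)|^2d\xi=\frac1{2\beta\pi^2}\iint\frac{(f(x)-f(y))^2}{(x-y)^2}\,dx\,dy ,$$
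where $\hat f(\xi)=\int e^{-\mathrm i\xi x}f(x)\,dx$. The martingale central limit theorem completes the proof. ∎

## Appendix A. Auxiliary proofs

### A.1 Most indices lie in the bulk

Suppose that $\mathbb E\operatorname{Tr}H^2\le KN$, and let $b=N^{-1/4}$. If $\rho(x)<\kappa$, then the mean spectral measure of $[x-b,x+b]$ is at most $2\pi\kappa b$.

Divide $[-R,R]$ into intervals of length $b$. An interval that is not contained in $I_\kappa$ holds at most $2\pi\kappa bN+1$ of the $\gamma_i$. At most $KN/R^2+2$ of the $\gamma_i$ lie outside $[-R,R]$. Taking $R=\kappa^{-1/3}$ gives the bound $O(\kappa^{2/3}N)$ stated in Section 2.

### A.2 Polynomial potentials

In Example 4, let $\mathfrak B_R=\{\max_a\|H_a\|\le R\}$. Suppose that $\nabla^2U\ge K^{-1}$ everywhere, that $\nabla^2U\le K$ on $\mathfrak B_{R+1}$, and that $\mathfrak B_R$ has probability at least $1-e^{-N/K}$. We show that the convergence statements of Theorems 2.1–2.4 still hold for $H_1$.

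The function $U_0=U-\|\cdot\|_2^2/(4K)$ satisfies, for $x,y\in\mathfrak B_{R+1}$,
$$U_0(x)-U_0(y)-\nabla U_0(y)\cdot(x-y)\ge\frac1{4K^3}\|\nabla U_0(x)-\nabla U_0(y)\|_2^2 .$$
By [2], this inequality implies that $U_0$ extends from $\mathfrak B_{R+1}$ to a convex function with $2K^3$-Lipschitz gradient. Adding back the quadratic term defines a law $\tilde\mu$ covered by Example 4. On $\mathfrak B_{R+1}$, it is proportional to the original law.

The Poincaré inequality for $\tilde\mu$, applied to $\min\{1,(R+1-\max_a\|H_a\|)_+\}$, gives
$$\tilde\mu(\mathfrak B_R)\,\tilde\mu(\mathfrak B_{R+1}^c)\le C\tilde\mu(\mathfrak B_{R+1}\setminus\mathfrak B_R)\le Ce^{-N/K}\tilde\mu(\mathfrak B_R).$$
So the two laws are within $Ce^{-N/K}$ in total variation. Their densities of states and the means of their linear statistics then differ by exponentially small amounts. By Section 8.1, their bulk classical locations differ by $O(\ell^3/N)$. Convergence in distribution and in probability therefore transfers from $\tilde\mu$ to the original law.

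## References

1. S. Aida and D. Stroock. Moment estimates derived from Poincaré and logarithmic Sobolev inequalities. *Math. Res. Lett.* 1, 1994.
2. D. Azagra and C. Mudarra. An extension theorem for convex functions of class $C^{1,1}$ on Hilbert spaces. *J. Math. Anal. Appl.* 446, 2017.
3. D. Bakry, I. Gentil and M. Ledoux. *Analysis and Geometry of Markov Diffusion Operators.* Springer, 2014.
4. P. Bizeul, B. Klartag and J. Lehec. Presenting a proof of the Kannan–Lovász–Simonovits conjecture. arXiv:2610.05474. See also K. Balasubramanian and S. Kasiviswanathan, arXiv:2610.07728, and the references there to the proof of Song and Zhang.
5. P. Bourgade, P. Lopatto and O. Zeitouni. Optimal rigidity and maximum of the characteristic polynomial of Wigner matrices. *Geom. Funct. Anal.* 35, 2025.
6. P. Bourgade and K. Mody. Gaussian fluctuations of the determinant of Wigner matrices. *Electron. J. Probab.* 24, 2019.
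7. P. Bourgade, K. Mody and M. Pain. Optimal local law and central limit theorem for $\beta$-ensembles. *Comm. Math. Phys.* 390, 2022.
8. S. Chatterjee. An error bound in the Sudakov–Fernique inequality. arXiv:math/0510424.
9. T. Claeys, B. Fahs, G. Lambert and C. Webb. How much can the eigenvalues of a random Hermitian matrix fluctuate? *Duke Math. J.* 170, 2021.
10. J. Ding, R. Roy and O. Zeitouni. Convergence of the centered maximum of log-correlated Gaussian fields. *Ann. Probab.* 45, 2017.
11. A. El Alaoui and A. Montanari. An information-theoretic view of stochastic localization. *IEEE Trans. Inform. Theory* 68, 2022.
12. R. Eldan. Thin shell implies spectral gap up to polylog via a stochastic localization scheme. *Geom. Funct. Anal.* 23, 2013.
13. R. Eldan, D. Mikulincer and A. Zhai. The CLT in high dimensions: quantitative bounds via martingale embedding. *Ann. Probab.* 48, 2020.
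14. L. Erdős and J. Lee. Mesoscopic eigenvalue statistics for correlated random matrices. arXiv:2607.05848.
15. A. Figalli and A. Guionnet. Universality in several-matrix models via approximate transport maps. *Acta Math.* 217, 2016.
16. J. Gustavsson. Gaussian fluctuations of eigenvalues in the GUE. *Ann. Inst. Henri Poincaré Probab. Stat.* 41, 2005.
17. J. Huang and B. Landon. Rigidity and a mesoscopic central limit theorem for Dyson Brownian motion for general $\beta$ and potentials. *Probab. Theory Related Fields* 175, 2019.
18. D. Jekel. An elementary approach to free entropy theory for convex potentials. *Anal. PDE* 13, 2020.
19. T. Krüger and Y. Nemish. Mesoscopic spectral CLT for block correlated random matrices. arXiv:2303.17020.
20. B. Landon, P. Lopatto and P. Sosoe. Single eigenvalue fluctuations of general Wigner-type matrices. *Probab. Theory Related Fields* 188, 2024.
21. B. Landon and P. Sosoe. Applications of mesoscopic CLTs in random matrix theory. *Ann. Appl. Probab.* 30, 2020.
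22. S. O'Rourke. Gaussian fluctuations of eigenvalues in Wigner random matrices. *J. Stat. Phys.* 138, 2010.
23. V. Riabov. Mesoscopic eigenvalue statistics for Wigner-type matrices. *Ann. Inst. Henri Poincaré Probab. Stat.* 61, 2025.
24. P. von Soosten and S. Warzel. Random characteristics for Wigner matrices. *Electron. Commun. Probab.* 24, 2019.
25. T. Tao and V. Vu. Random matrices: universality of local eigenvalue statistics. *Acta Math.* 206, 2011.
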